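\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Qpb}{\overline{\mathbb{Q}}_p}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\bn}{\mathbf{n}}
\DeclareMathOperator{\crys}{crys}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\Sym}{Sym}
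\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\WD}{WD}

\begin{document}
\title{Automorphic forms for a definite $SO_7$ and\\ the symmetric cube Bloch--Kato conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F$ be a non-CM cuspidal eigenform of weight at least $4$ and trivial nebentypus whose symmetric cube $L$-function has a zero of odd order at the center. Mundy proved, under two conjectures about $G_2$ and some local hypotheses, that the corresponding $p$-adic Bloch--Kato Selmer group is nonzero. We give a short proof which drops the local hypotheses and uses the endoscopic classification for $SO_7$ in place of the conjectures.

We deform a nontempered automorphic representation of a definite form of $SO_7$ in a one-parameter family and apply Ribet's lemma. One Hecke operator at each bad prime gives the Selmer condition there, by the same argument at $p$ as away from $p$.
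\end{abstract}

\tableofcontents

\section*{Introduction}

Fix a prime $p$ and a cuspidal eigenform $F$ of weight $k$ on $\Gamma_0(N)$. Write $\chi$ for the $p$-adic cyclotomic character and $\rho_F$ for the Galois representation of $F$, with determinant $\chi^{k-1}$. Put
\[V_F=\Sym^3(\rho_F)(\tfrac{4-3k}{2}),\]
so that $V_F\cong V_F^\vee(1)$. According to Bloch and Kato, the dimension of the Selmer group $H_f^1(\Q,V_F)$ should be the order of vanishing of $L(s,\Sym^3(\rho_F))$ at its central point. We prove the following case of this prediction.

\begin{introthm}
\label{thmA}
Suppose that $k\geq 4$, that $F$ is not CM, and that $L(s,\Sym^3(\rho_F))$ vanishes to odd order at its central point. Then $H_f^1(\Q,V_F)\ne 0$.
\end{introthm}

This contains the main theorem of Mundy \cite{Mun22}. That theorem assumes in addition that none of $p$, $4$, $9$ divides $N$ and that the Hecke polynomial of $F$ at $p$ has simple roots. It is also conditional on a multiplicity formula for $G_2$ and on a lifting from $G_2$ to $GL_7$.

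The general strategy goes back to Ribet \cite{Rib76}, and at the central point to Skinner--Urban \cite{SU06} and Bella\"iche--Chenevier \cite{BC04,BC09}. One finds an automorphic representation with reducible Galois representation, deforms it $p$-adically, and reads off an extension from a lattice in the deformation. Mundy does this on the split group $G_2$. There the deformation requires computations of Eisenstein cohomology and of overconvergent multiplicities, and the primes dividing $N$ are treated case by case with the theory of types. Moreover, $V_F$ is not a constituent of the reducible representation, and it has to be extracted with the help of a trilinear form.

We instead regard $V_F$ simply as a four-dimensional symplectic representation, and we deform $V_F\oplus\chi\oplus 1$ on the group $SO_7$ of the root lattice $\mathrm{E}_7$. This group is compact at infinity and split at every prime. The proof then applies to a larger class of representations.

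\begin{introthm}
\label{thmB}
Let $\tau$ be a self dual cuspidal automorphic representation of $GL_4(\A)$ of symplectic type, with infinitesimal character $\{\pm w_1,\pm w_2\}$, where $w_1>w_2>\frac12$ lie in $\frac12+\Z$. Let $V$ be the semisimple $p$-adic Galois representation attached to $\tau\otimes\vert\det\vert^{1/2}$. If $\epsilon(1/2,\tau)=-1$, then $H_f^1(\Q,V)\ne 0$.
\end{introthm}

Here is an outline. In Section \ref{secgroup} we define one Hecke operator $T_\ell$ for each prime $\ell$. In Section \ref{secaut} we show that, at a bad prime $\ell$, its nonzero eigenvalues are Frobenius eigenvalues on the inertia invariants of the associated Galois representation, or on $D_{\crys}$ if $\ell=p$. We also use the root number to produce an automorphic form with Galois representation $V\oplus\chi\oplus 1$ on which $T_\ell=1$ at every bad prime. In Section \ref{secdeform} we put this form in a family, using polynomials of growing degree as coefficients. In Section \ref{secgalois}, Ribet's lemma gives a nonsplit extension of $1$ by a summand of $V\oplus\chi$. The existence of a Frobenius eigenvector is a closed condition, and the eigenvalue $1$ can only come from the quotient $1$. So the extension satisfies every Selmer condition. As $H_f^1(\Q,\chi)=0$, the theorem follows.

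The closest earlier argument is that of \cite[Chapter 8]{BC09}, which uses definite unitary groups and excludes dimensions divisible by $4$. From it we take the use of a definite group, the shape of the Arthur parameter, the choice of the eigenvalue $1$ at $p$, and the appeal to Kisin's theorem on crystalline periods. Manji, Th{\o}gersen and Wu \cite{MTW26} make the same choice at $p$ in a one-parameter family through a Saito--Kurokawa lift. The explicit multiplicity formula for our group is due to Chenevier--Renard \cite{CR15} and Ta\"ibi \cite{Tai19}, and Section \ref{secdeform} is a stripped-down form of the constructions of \cite{Che04,Loe11}. The main saving here comes from treating every bad prime like $p$, which removes the need to bound monodromy in the family. For $GL_2$, this use of the operators $U_\ell$ is a familiar device. Mundy has announced a version of the Skinner--Urban method for split odd orthogonal groups, and his preprint \cite{Mun26} concerns the degeneration of monodromy in Eisenstein congruences for classical groups. We use nothing from that work and have not compared our results with it in detail, so we claim no priority for Theorem \ref{thmB}.

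The automorphic results we quote are stated in Section \ref{subsecbackground}. Theorems \ref{thmlocal} and \ref{thmglobal} there take the place of Mundy's two conjectures. They rest on Arthur's classification \cite{Art13}, which when published depended on several results not yet written, including the twisted weighted fundamental lemma. These have since been supplied in the preprints \cite{AGIKMS,HD26}.

\section*{Notation and conventions}

\subsubsection*{Galois theory}
We identify $\Qpb$ with $\C$. Unless stated otherwise, Galois representations are continuous and finite dimensional over $\Qpb$. The element $\Frob_\ell$ is a geometric Frobenius, and the local Langlands correspondence $\rec$ is normalized so that it matches a uniformizer. The Hodge--Tate weight of $\chi$ is $-1$. For a representation $W$ of $G_\Q$ we put
\[D_\ell(W)=W^{I_\ell}\quad(\ell\ne p),\qquad D_p(W)=D_{\crys}(W),\]
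and we write $\varphi$ for $\Frob_\ell$ or the crystalline Frobenius, respectively. These functors are left exact.

If $W$ is de Rham at $p$, it has a Frobenius semisimple Weil--Deligne representation $\WD_\ell(W)$ at every $\ell$. The eigenvalues of $\varphi$ on $D_\ell(W)$ are then those of $\Frob_\ell$ on the inertia invariants in the kernel of the monodromy operator. We write $\nu_a$ for the $a$-dimensional irreducible representation of $SL_2(\C)$. If $\omega$ is a representation of the Weil group, the kernel of monodromy in $\omega\boxtimes\nu_a$ is $\omega\vert\cdot\vert^{(a-1)/2}$.

The group $H_f^1(\Q,W)$ consists of the classes of extensions $0\to W\to\mc{E}\to\Qpb\to 0$ for which $D_\ell(\mc{E})\to D_\ell(\Qpb)$ is nonzero for every prime $\ell$. It is additive in $W$. By Kummer theory and \cite[Example 3.9]{BK90}, we have $H_f^1(\Q,\chi)=\Z^\times\otimes\Qpb=0$.

\subsubsection*{Affinoid algebras}
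A \textit{point} of an affinoid $\Q_p$-algebra $A$ is a $\Q_p$-algebra map $x:A\to\Qpb$. We write $a(x)$ for the image of $a\in A$, and $L_x=L\otimes_{A,x}\Qpb$ for an $A$-module $L$. Finite $A$-modules carry their canonical topology, for which linear maps are continuous and injective ones are closed embeddings.

\section{The group $SO_7$}
\label{secgroup}
This section introduces the group we work with and its Hecke operators.

\subsection{Structure of the group}
Let $G$ be the special orthogonal group of the root lattice $\mathrm{E}_7$. The group $G(\R)$ is compact. For each prime $\ell$, the lattice $\mathrm{E}_7\otimes\Z_\ell$ has a basis in which its quadratic form is $x_0x_6+x_1x_5+x_2x_4-x_3^2$, and we fix such a basis. So $G$ is split over $\Z_\ell$, with dual group $Sp_6(\C)$. Over $\Z_\ell$, consider the cocharacter
\[\mu(t)=\diag(t^{-1},1,1,1,1,1,t).\]
Its centralizer is $M=GL_1\times SO_5$, the first factor being embedded by $\mu$. Let $P=MN_P$ be the parabolic subgroup such that $\mu(t)$ acts on $N_P\cong\mathbb{G}_a^5$ as multiplication by $t$. Its modulus character sends $\mu(t)$ to $\vert t\vert^5$.

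We write $E_\lambda$ for the irreducible algebraic representation of $G$ of highest weight $\lambda=(\lambda_1\geq\lambda_2\geq\lambda_3\geq 0)$. It is self dual, and $\lambda_1$ is the largest weight of $\mu$ on it. An automorphic representation $\pi$ of $G(\A)$ has \textit{weight} $\lambda$ if $\pi_\infty\cong E_\lambda$.

\subsection{Hecke operators}
Given a finite set of primes $S$ containing $p$ and an integer $r\geq 1$, let $K=\prod_\ell K_\ell$, where
\[K_\ell=G(\Z_\ell)\quad(\ell\notin S),\qquad K_\ell=\mu(\Z_\ell^\times)\cdot\ker\bigl(G(\Z_\ell)\to G(\Z/\ell^r\Z)\bigr)\quad(\ell\in S).\]
For every prime $\ell$ we define
\[T_\ell=\ell^{-3}[K_\ell\,\mu(\ell)K_\ell].\]
Let $\pi_\ell$ be an irreducible smooth representation of $G(\Q_\ell)$. We call a character $\xi$ of $\Q_\ell^\times$ an \textit{exponent} of $\pi_\ell$ if the normalized Jacquet module of $\pi_\ell$ along $P$ has an irreducible subquotient of the form $\xi\boxtimes\sigma$.

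\begin{lemma}
\label{lemhecke}
\textup{(a)} If $\ell\notin S$ and $\pi_\ell$ is unramified with Satake parameter $c\in Sp_6(\C)$, then $T_\ell$ acts on $\pi_\ell^{K_\ell}$ by $\ell^{-1/2}\tr(c)$.

\textup{(b)} If $\ell\in S$, then every nonzero eigenvalue of $T_\ell$ on $\pi_\ell^{K_\ell}$ equals $\ell^{-1/2}\xi(\ell)$ for an unramified exponent $\xi$ of $\pi_\ell$. If $r$ is large enough, every unramified exponent gives an eigenvalue in this way.
\end{lemma}

\begin{proof}
The cocharacter $\mu$ is minuscule, so the Satake transform of $[K_\ell\mu(\ell)K_\ell]$ is $\ell^{5/2}\tr$; see \cite[\S 3]{Gro98}. This gives (a).

For $\ell\in S$, the group $K_\ell$ has an Iwahori factorization with respect to $P$. By \cite[\S 4.1]{Cas95}, the space $\pi_\ell^{K_\ell}$ therefore surjects onto the $(K_\ell\cap M)$-invariants of the unnormalized Jacquet module, and $[K_\ell\mu(\ell)K_\ell]$ is nilpotent on the kernel and acts on the quotient as $\ell^5\mu(\ell)$. So the nonzero eigenvalues of $T_\ell$ are the numbers $\ell^{-3}\ell^5\ell^{-5/2}\xi(\ell)$, for those subquotients $\xi\boxtimes\sigma$ with a nonzero $(K_\ell\cap M)$-fixed vector. Since $K_\ell\cap M$ is the product of $\Z_\ell^\times$ and the principal congruence subgroup of level $\ell^r$ in $SO_5(\Z_\ell)$, this gives (b).
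\end{proof}

\section{Automorphic representations}
\label{secaut}
After stating the results we quote, we interpret the operators $T_\ell$ on the Galois side and construct the representation to be deformed.

\subsection{Background on the endoscopic classification}
\label{subsecbackground}

\begin{theorem}
\label{thmgalois}
Let $\tau$ be a self dual cuspidal automorphic representation of $GL_n(\A)$ and let $c\in\frac12\Z$. Suppose that the infinitesimal character of $\tau\otimes\vert\det\vert^c$ consists of $n$ distinct integers. Then every $\tau_\ell$ is tempered. There is a semisimple representation $R(\tau,c)$ of $G_\Q$, de Rham at $p$ with Hodge--Tate weights the negatives of these integers, such that
\[\WD_\ell(R(\tau,c))\cong\rec(\tau_\ell)\vert\cdot\vert^c\]
for every prime $\ell$, including $\ell=p$.
\end{theorem}

This is the work of many people; see \cite[Theorem 2.1.1]{BLGGT} and \cite{Car12,Car14}. (The last two are stated over CM fields, and apply after a twist and a base change to a suitable imaginary quadratic field split at $\ell$.) The representation $V$ of Theorem \ref{thmB} is $R(\tau,1/2)$.

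An \textit{Arthur parameter} for $G$ is a formal sum $\psi=\boxplus_i\,\tau_i[d_i]$ of distinct terms. Here $\tau_i$ is a self dual cuspidal automorphic representation of $GL_{n_i}(\A)$, symplectic if $d_i$ is odd and orthogonal if $d_i$ is even, and $\sum n_id_i=6$. At a place $v$ we put
\[\psi_v=\bigoplus_i\rec(\tau_{i,v})\boxtimes\nu_{d_i},\qquad\phi_{\psi_v}=\bigoplus_{i,j}\rec(\tau_{i,v})\vert\cdot\vert^j,\]
where $j$ runs from $-\frac{d_i-1}{2}$ to $\frac{d_i-1}{2}$ in steps of $1$. We say that $\psi$ has \textit{weight} $\lambda$ if the infinitesimal character of $\phi_{\psi_\infty}$ is
\[\{\pm(\lambda_1+\tfrac52),\ \pm(\lambda_2+\tfrac32),\ \pm(\lambda_3+\tfrac12)\}.\]
Assume this holds. Then Theorem \ref{thmgalois} applies to each pair $(\tau_i,j+\frac12)$, so $\psi_\ell$ is bounded on the Weil group. Arthur \cite[Theorem 1.5.1]{Art13} attaches to $\psi_\ell$ a finite packet $\Pi_{\psi_\ell}$ of irreducible representations $\pi_\ell$ of $G(\Q_\ell)$, each with a character $\langle\cdot,\pi_\ell\rangle$ of the centralizer of $\psi_\ell$ in $Sp_6(\C)$.

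\begin{theorem}
\label{thmlocal}
\textup{(a)} The packet $\Pi_{\psi_\ell}$ contains the $L$-packet of $\phi_{\psi_\ell}$, compatibly with the characters $\langle\cdot,\pi_\ell\rangle$.

\textup{(b)} If $\pi_\ell\in\Pi_{\psi_\ell}$ is unramified, then so is $\phi_{\psi_\ell}$, and $\phi_{\psi_\ell}(\Frob_\ell)$ is the Satake parameter of $\pi_\ell$.

\textup{(c)} Every exponent of a member of $\Pi_{\psi_\ell}$ has the form $\omega\vert\cdot\vert^{(a-d)/2}$, where $\omega$ is a unitary character and $\omega\boxtimes\nu_a\boxtimes\nu_d$ is a summand of $\psi_\ell$.
\end{theorem}

Part (a) is \cite[Proposition 7.4.1]{Art13}, and (b) follows from it and \cite[Lemma 4.1.1]{Tai17}. Part (c) is due to M{\oe}glin; see \cite[Proposition 8.3]{Xu17}. Its analogue for $SO_3$ says that the Steinberg representation, with $(a,d)=(2,1)$, has exponent $\vert\cdot\vert^{1/2}$, and that the trivial representation, with $(a,d)=(1,2)$, has exponent $\vert\cdot\vert^{-1/2}$.

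Let $s_i\in Sp_6(\C)$ act by $-1$ on the $i$th summand of $\psi$ and by $1$ on the others. Let $e_i$ count how many of the two numbers $\lambda_1+\frac52$ and $\lambda_3+\frac12$ come from the $i$th summand.

\begin{theorem}
\label{thmglobal}
\textup{(a)} Every automorphic representation $\pi$ of $G(\A)$ of weight $\lambda$ has a unique parameter $\psi$ of weight $\lambda$ such that $\pi_\ell\in\Pi_{\psi_\ell}$ for all $\ell$.

\textup{(b)} Let $\psi$ have weight $\lambda$, and let $\pi_\ell\in\Pi_{\psi_\ell}$ be given for all $\ell$, almost all unramified. Then $E_\lambda\otimes\bigotimes'_\ell\pi_\ell$ is automorphic if, for every $i$,
\[(-1)^{e_i}\prod_\ell\langle s_i,\pi_\ell\rangle=\prod_{i'\ne i}\epsilon(1/2,\tau_i\times\tau_{i'})^{\min(d_i,d_{i'})}.\]
\end{theorem}

This is Arthur's multiplicity formula for $G$, proved in \cite[Theorem 4.0.1]{Tai19}, with the signs written out as in \cite[\S 3.30]{CR15}. The factor $(-1)^{e_i}$ is the archimedean sign. It is the value at $s_i$ of the half sum $(3,2,1)$ of the positive roots of $Sp_6$.

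\subsection{Hecke eigenvalues as Frobenius eigenvalues}
For an automorphic representation $\pi$ of $G(\A)$ with parameter $\psi$, we define
\[R_\pi=\bigoplus_{i,j}R(\tau_i,j+\tfrac12),\qquad\text{so that}\qquad\WD_\ell(R_\pi)\cong\phi_{\psi_\ell}\vert\cdot\vert^{1/2}.\]

\begin{proposition}
\label{propRpi}
Suppose that $\pi$ has weight $\lambda$ and that $\pi_f^K\ne 0$.

\textup{(a)} If $\ell\notin S$, then $R_\pi$ is unramified at $\ell$ and $T_\ell$ acts on $\pi_\ell^{K_\ell}$ by $\tr R_\pi(\Frob_\ell)$. The eigenvalues of $R_\pi(\Frob_\ell)$ have complex absolute value at least $\ell^{-3}$.

\textup{(b)} The representation $R_\pi$ is de Rham at $p$, with all Hodge--Tate weights at least $-\lambda_1-3$.

\textup{(c)} If $\ell\in S$, then every nonzero eigenvalue of $T_\ell$ on $\pi_\ell^{K_\ell}$ is an eigenvalue of $\varphi$ on $D_\ell(R_\pi)$.
\end{proposition}

\begin{proof}
The first assertion of (a) follows from Theorem \ref{thmlocal} (b) and Lemma \ref{lemhecke} (a). The second holds because the $\tau_{i,\ell}$ are tempered and $j\leq\frac52$. Part (b) follows from Theorem \ref{thmgalois}.

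By Lemma \ref{lemhecke} (b) and Theorem \ref{thmlocal} (c), an eigenvalue as in (c) equals $\ell^{-1/2}\xi(\ell)$, where $\xi=\omega\vert\cdot\vert^{(a-d)/2}$ is unramified and $\omega\boxtimes\nu_a\boxtimes\nu_d$ is a summand of $\psi_\ell$. Take $j=-\frac{d-1}{2}$. Then $\WD_\ell(R_\pi)$ has the summand $\omega\vert\cdot\vert^{j+1/2}\boxtimes\nu_a$. The kernel of monodromy in this summand is the unramified character $\xi\vert\cdot\vert^{1/2}$, whose value at $\Frob_\ell$ is the given eigenvalue.
\end{proof}

\subsection{Occurrence of a Langlands quotient in the automorphic spectrum}
From now on, $\tau$ and $V$ are as in Theorem \ref{thmB}, and $\epsilon(1/2,\tau)=-1$. Put $\lambda^0=(w_1-\frac52,w_2-\frac32,0)$. This weight is dominant because $w_1>w_2>\frac12$.

\begin{proposition}
\label{proppi0}
There is an automorphic representation $\pi_0$ of $G(\A)$ of weight $\lambda^0$ with
\[R_{\pi_0}=V\oplus\chi\oplus 1,\]
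and there is a choice of $S$ and $r$, such that $\pi_0$ is unramified outside $S$ and $T_\ell$ has the eigenvalue $1$ on $\pi_{0,\ell}^{K_\ell}$ for every $\ell\in S$.
\end{proposition}

\begin{proof}
The parameter $\psi=\tau[1]\boxplus 1[2]$ has weight $\lambda^0$, and $e_1=e_2=1$. Let $\sigma_\ell$ be the member with trivial character of the tempered $L$-packet of $SO_5(\Q_\ell)$ attached to $\rec(\tau_\ell)$. Let $\pi_{0,\ell}$ be the Langlands quotient of the normalized induction of $\vert\cdot\vert^{1/2}\boxtimes\sigma_\ell$ from $P$. This is the member with trivial character of the $L$-packet of $\phi_{\psi_\ell}$, and it is unramified for almost all $\ell$. By Theorem \ref{thmlocal} (a), both conditions in Theorem \ref{thmglobal} (b) read $-1=\epsilon(1/2,\tau)$. So $\pi_0=E_{\lambda^0}\otimes\bigotimes'_\ell\pi_{0,\ell}$ is automorphic, with parameter $\psi$.

The Langlands quotient $\pi_{0,\ell}$ is the image of the standard intertwining operator, so it embeds in the induction of $\vert\cdot\vert^{-1/2}\boxtimes\sigma_\ell$. By Frobenius reciprocity it has the exponent $\vert\cdot\vert^{-1/2}$. Let $S$ consist of $p$ and the primes where $\pi_0$ ramifies. For large $r$, Lemma \ref{lemhecke} (b) gives the eigenvalue $\ell^{-1/2}\vert\ell\vert^{-1/2}=1$.
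\end{proof}

We fix this $\pi_0$, $S$ and $r$. The eigenvalue $1$ singles out the trivial summand of $R_{\pi_0}$, in the following sense.

\begin{lemma}
\label{lemnoone}
If every Jordan--H\"older factor of $W$ occurs in $V\oplus\chi$, then $D_\ell(W)^{\varphi=1}=0$ for all $\ell$. In particular, the trivial representation occurs exactly once in $R_{\pi_0}$.
\end{lemma}

\begin{proof}
By left exactness and the semisimplicity of $V$, we may take $W=V$ or $W=\chi$. On $D_\ell(V)$ the eigenvalues of $\varphi$ have complex absolute value at most $\ell^{-1/2}$, because $\tau_\ell$ is tempered. On $D_\ell(\chi)$ we have $\varphi=\ell^{-1}$.
\end{proof}

\section{The $p$-adic deformation}
\label{secdeform}
We now deform $\pi_0$ by tensoring its coefficient system with the symmetric powers of the standard representation of $G$.

\subsection{Spaces of $p$-adic automorphic forms}
Let $\Delta\subset GL_7(\Q_p)$ be the monoid generated by $K_p$ and
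\[t=p\,\mu(p)=\diag(1,p,p,p,p,p,p^2).\]
For a $\Q_p[\Delta]$-module $X$, let $\mc{M}(X)$ be the space of functions $f:G(\Q)\backslash G(\A_f)\to X$ with $f(gy)=y_p^{-1}f(g)$ for all $y\in K$. Writing $K_\ell\mu(\ell)K_\ell=\coprod_i g_iK_\ell$, we have commuting operators
\[(T_\ell f)(g)=\ell^{-3}\sum_i f(gg_i)\quad(\ell\ne p),\qquad(Uf)(g)=p^{-3}\sum_i(pg_i)\cdot f(gg_i)\quad(\ell=p).\]
The set $G(\Q)\backslash G(\A_f)/K$ is finite and $G(\R)$ is compact. So $\mc{M}(X)$ is a finite direct sum of spaces $X^\Gamma$, for finite subgroups $\Gamma\subset K_p$. In particular $\mc{M}$ is exact and commutes with extension of scalars.

Let $z=(z_1,\dotsc,z_6)$ be a row of variables. For $\gamma\in\Delta$, define $J(\gamma,z)$ and $z\gamma$ by
\[(1,z)\,\gamma=J(\gamma,z)\cdot(1,z\gamma).\]
Modulo $p$, the matrix $\gamma$ is diagonal with nonzero first entry. Hence $J(\gamma,z)\in\Z_p^\times+p\Z_p[z]$, and $z\gamma$ has entries in $\Z_p\langle z\rangle$. Let $\Delta\subset\Q_p^\times\times G(\Q_p)$ act on $E=E_{\lambda^0}(\Q_p)$ through $G(\Q_p)$, and give $E$ the norm defined by a $K_p$-stable lattice. For an integer $n\geq 0$, the formula
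\begin{equation}
\label{eqaction}
(\gamma f)(z)=J(\gamma,z)^n\,\gamma\cdot f(z\gamma)
\end{equation}
defines an action of $\Delta$ on the Banach space $\mc{B}_n=\Q_p\langle z\rangle\otimes E$, in which $K_p$ acts by isometries. The polynomials of degree at most $n$ form a submodule $X_n\cong\Sym^n(\Q_p^7)\otimes E$. As this is an algebraic representation, we have the usual comparison \cite[\S 8]{Gro99}
\begin{equation}
\label{eqclassical}
\mc{M}(X_n)\otimes\Qpb\cong\bigoplus_\pi\bigl(\pi_\infty\otimes_{\Q_p}X_n\bigr)^{G(\R)}\otimes\pi_f^K,
\end{equation}
where $\pi$ runs through the automorphic representations of $G(\A)$, with multiplicity. It respects $T_\ell$ for $\ell\ne p$. It carries $U$ to $p^nT_p$, since the scalar $p$ acts on $X_n$ by $p^n$.

\begin{lemma}
\label{lemclassical}
For large $n$, every eigenvector of $U$ in $\mc{M}(\mc{B}_n)\otimes\Qpb$ whose eigenvalue has valuation at most $0$ lies in $\mc{M}(X_n)\otimes\Qpb$.
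\end{lemma}

\begin{proof}
The element $t$ multiplies a monomial of degree $d$ in $z$ by a multiple of $p^d$. So its norm on $\mc{B}_n/X_n$ is at most $Cp^{-n}$, where $C$ is its norm on $E$. For the supremum norm on $\mc{M}(\mc{B}_n/X_n)$, the operator $U$ therefore has norm at most $Cp^{3-n}$. This is less than $1$ for large $n$, so the eigenvector maps to zero in this quotient.
\end{proof}

Now we let $n$ vary. For $m\geq 1$ and a variable $\bn$, put $c=(p-1)p^m$ and $\mc{O}=\Q_p\langle\bn/p^m\rangle$. For $u\in\Z_p^\times+p\Z_p\langle z\rangle$, define
\[u^{\bn}=\exp\bigl(\tfrac{\bn}{c}\log(u^c)\bigr)\in\Z_p\langle\bn/p^m,z\rangle^\times.\]
With $\bn$ in place of $n$, formula \eqref{eqaction} defines an action of $\Delta$ on $\mc{B}=\mc{O}\langle z\rangle\otimes E$. Its fiber at $n\in c\Z_{\geq 0}$ is $\mc{B}_n$.

\subsection{The one-parameter family}

\begin{proposition}
\label{propfamily}
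For large $m$, there are a domain $A\supset\mc{O}$ finite over $\mc{O}$, elements $a_\ell\in A$ for all primes $\ell$, a point $x_0$ of $A$, and an infinite set $Z$ of points of $A$, with the following properties. For $x\in Z\cup\{x_0\}$, write
\[n_x=\bn(x),\qquad\alpha_\ell(x)=a_\ell(x)\quad(\ell\ne p),\qquad\alpha_p(x)=p^{-n_x}a_p(x).\]

\textup{(a)} The $a_\ell$ lie in a compact subset of $A$, and $a_p\in A^\times$.

\textup{(b)} We have $n_{x_0}=0$, and the $n_x$ for $x\in Z$ are distinct positive multiples of $c$.

\textup{(c)} For $x\in Z\cup\{x_0\}$, there is an automorphic representation $\pi_x$, of a weight $\lambda$ with $\lambda_1\leq\lambda_1^0+n_x$, such that $\alpha_\ell(x)$ is an eigenvalue of $T_\ell$ on $\pi_{x,\ell}^{K_\ell}$ for all $\ell$. Moreover $\alpha_\ell(x)\ne 0$ for $\ell\in S$, and $v_p(\alpha_p(x))\leq-n_x$.

\textup{(d)} We have $\pi_{x_0}=\pi_0$, and $\alpha_\ell(x_0)=1$ for $\ell\in S$.
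\end{proposition}

\begin{proof}
The module $\mc{M}(\mc{B})$ is a direct summand of an orthonormalizable Banach $\mc{O}$-module. The operator $U$ is compact on it, because $t$ is compact on $\mc{B}$. By Riesz theory (\cite[\S\S A4--A5]{Col97}, \cite[\S\S 3--4]{Buz07}), after increasing $m$ it has a finite free direct summand $H$, stable under all our operators and with $U$ invertible on it, whose fiber at each point is the sum of the generalized eigenspaces of $U$ with eigenvalues of valuation at most $0$.

The $T_\ell$ with $\ell\ne p$ have norm at most $1$, so their matrices in a basis of $H$ are uniformly bounded. The unit ball of $\mc{O}$ lies in $\Z_p[\![\bn/p^m]\!]$, which is a compact subset of $\Q_p\langle\bn/p^{m+1}\rangle$. So after increasing $m$ once more, the $T_\ell$ lie in a compact subset of $\End_{\mc{O}}(H)$.

Let $\mathbb{T}\subset\End_{\mc{O}}(H)$ be the $\mc{O}$-algebra generated by $U$ and these $T_\ell$. By Proposition \ref{proppi0} and \eqref{eqclassical} with $n=0$, the representation $\pi_0$ gives a point $x_0$ of $\mathbb{T}$ at which $U$ and the $T_\ell$ with $\ell\in S\setminus\{p\}$ take the value $1$. Let $A$ be the quotient of $\mathbb{T}$ by a minimal prime contained in $\ker x_0$. Let $a_p$ and $a_\ell$ be the images of $U$ and $T_\ell$. Since $\mathbb{T}$ is torsion free over $\mc{O}$, the map $\mc{O}\to A$ is injective. It is also finite, so we can choose a point $x$ of $A$ above each large multiple $n$ of $c$. These points form $Z$.

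Because $H$ is a faithful finite $\mathbb{T}$-module, such an $x$ is the system of eigenvalues of an eigenvector in the fiber of $H$ at $n$. In particular $v_p(a_p(x))\leq 0$. Lemma \ref{lemclassical} and \eqref{eqclassical} now give $\pi_x$. The bound on $\lambda_1$ holds because the largest weight of $\mu$ on $X_n$ is $\lambda_1^0+n$. Finally, for $\ell\in S$ the element $a_\ell$ is nonzero at $x_0$. It thus has finitely many zeros on the one-dimensional domain $A$, and we remove them from $Z$.
\end{proof}

By (b), every infinite subset of $Z$ is Zariski dense. The properties above persist if we replace $A$ by a domain which is a finite extension of it, and each point by one above it.

\section{Galois representations}
\label{secgalois}
In this section we interpolate the representations $R_{\pi_x}$, carry the eigenvalues $\alpha_\ell(x)$ to the point $x_0$, and construct the Selmer class. We write $G_S$ for the Galois group of the maximal extension of $\Q$ unramified outside $S$ and $\infty$.

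\subsection{Construction of a family of representations}
A \textit{lattice} in a representation of $G_S$ over $\Frac(A)$ will mean a finite $G_S$-stable $A$-submodule which spans it. The argument for the next proposition is standard; compare \cite[\S 7]{Che04}.

\begin{proposition}
\label{propgalfamily}
After a finite extension, $A$ is a Dedekind domain, and there are absolutely irreducible representations $R_1,\dotsc,R_q$ of $G_S$ over $\Frac(A)$ with the following properties. Each $R_i$ contains a lattice. For any lattices $L_i\subset R_i$, the action of $G_S$ on $L_i$ is continuous, and $\bigoplus_iL_{i,x}$ has semisimplification $R_{\pi_x}$ for all $x\in Z\cup\{x_0\}$.
\end{proposition}

\begin{proof}
Let $\Omega\subset A$ be a compact set containing the $a_\ell$. The evaluation map $A\to\prod_{x\in Z}\Qpb$ is continuous and injective, so it maps $\Omega$ homeomorphically onto a closed set. By Proposition \ref{propRpi} (a), the continuous map $g\mapsto(\tr R_{\pi_x}(g))_{x\in Z}$ sends all Frobenius elements into this set. By the Chebotarev density theorem, it therefore comes from a continuous map $\Theta:G_S\to A$ with $\Theta(\Frob_\ell)=a_\ell$. This is a pseudocharacter of dimension $6$, as can be checked on $Z$. By density again, it specializes to $\tr R_{\pi_0}$ at $x_0$.

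By \cite[Theorem 1]{Tay91}, $\Theta$ is the trace of a direct sum $R=\bigoplus R_i$ of irreducible matrix representations over an algebraic closure of $\Frac(A)$. The span of $R(G_S)$ is a semisimple algebra in characteristic zero, so the trace form on it is nondegenerate. Choose a basis of it of the form $R(g_1),\dotsc,R(g_d)$, with dual basis $b_1,\dotsc,b_d$. Then
\[R(g)=\sum_j\Theta(gg_j)\,b_j\qquad(g\in G_S).\]
Replace $A$ by its integral closure in the field generated by the entries of the $b_j$. The formula shows that $R$ is defined over $\Frac(A)$, that $A[R(G_S)]$ is a finite $A$-module, and that $G_S$ maps continuously to it. This gives the existence of lattices and the continuity. The last assertion follows by comparing traces.
\end{proof}

Given lattices $L_i\subset R_i$, Burnside's theorem provides a nonzero $b\in A$ such that
\begin{equation}
\label{eqburnside}
\text{the image of $A[G_S]$ in $\End_A(L_i)$ contains $b\End_A(L_i)$, for all $i$.}
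\end{equation}
So the $L_{i,x}$ are irreducible when $b(x)\ne 0$. Hence
\begin{equation}
\label{eqsum}
R_{\pi_x}\cong\bigoplus_iL_{i,x}\qquad\text{for all but finitely many }x\in Z.
\end{equation}

\subsection{Construction of a lattice}
Let $\mf{m}=\ker x_0$ and $\kappa=A/\mf{m}$. By Lemma \ref{lemnoone}, the trivial representation occurs exactly once among the Jordan--H\"older factors of the $L_i/\mf{m}L_i$. These factors do not depend on the lattices, and we number the $R_i$ so that it occurs for $i=1$. The following is a form of Ribet's lemma.

\begin{lemma}
\label{lemribet}
There is a lattice $L\subset R_1$ such that every simple quotient of the $\kappa[G_S]$-module $L/\mf{m}L$ is the trivial representation.
\end{lemma}

\begin{proof}
Otherwise there is an infinite chain of lattices $L_1=L^{(0)}\supset L^{(1)}\supset\dotsb$ whose successive quotients are nontrivial simple $\kappa[G_S]$-modules. No $L^{(j)}$ lies in $\mf{m}L_1$, since the trivial representation occurs in $L_1/\mf{m}L_1$ but not in $L_1/L^{(j)}$. So after localizing at $\mf{m}$, each $L^{(j)}$ contains a basis vector of $L_1$, and hence contains $bL_1$ by \eqref{eqburnside}. This bounds the length of the chain, a contradiction.
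\end{proof}

From now on we take $L_1=L$.

\subsection{Specialization of Frobenius eigenvalues}
We use Kisin's theorem on the interpolation of crystalline periods \cite{Kis03}, in the following form.

\begin{theorem}[Kisin, Kedlaya--Pottharst--Xiao]
\label{thmkisin}
Let $L'$ be a finite projective $A$-module with a continuous action of $G_{\Q_p}$, and let $a\in A^\times$. The set of points $x$ such that $\Fil^0D_{\crys}(L_x')$ contains an eigenvector of $\varphi$ with eigenvalue $a(x)$ is Zariski closed.
\end{theorem}

\begin{proof}
Let $D$ be the $(\varphi,\Gamma)$-module of $L'$ over the relative Robba ring \cite[Theorem 2.2.17]{KPX14}, with $\varphi$ multiplied by $a^{-1}$. The condition on $x$ says that $H^0(D_x)\ne 0$, by \cite[Lemma 2.4.2]{BC09}. By \cite[Theorems 4.4.3 and 4.4.5]{KPX14}, there is a complex $C^0\to C^1\to C^2$ of finite projective $A$-modules whose fiber at each $x$ computes the cohomology of $D_x$. The locus where $C_x^0\to C_x^1$ is not injective is closed.
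\end{proof}

\begin{lemma}
\label{lemspecialize}
Fix $\ell\in S$ and $i$. If $\alpha_\ell(x)$ is an eigenvalue of $\varphi$ on $D_\ell(L_{i,x})$ for infinitely many $x\in Z$, then $D_\ell(L_{i,x_0})^{\varphi=1}\ne 0$.
\end{lemma}

\begin{proof}
Suppose first that $\ell\ne p$. The hypothesis at $x$ says that $\Frob_\ell-a_\ell$ and the $g-1$, for $g\in I_\ell$, kill a common nonzero vector of $L_{i,x}$. This condition is given by the vanishing of minors, so it is Zariski closed and holds at $x_0$, where $a_\ell(x_0)=1$.

Suppose now that $\ell=p$. Put $h=\lambda_1^0+3$ and $L'=L_i\otimes\chi^{-\bn-h}$. By \eqref{eqsum} and Propositions \ref{propRpi} (b) and \ref{propfamily} (c), for almost all $x\in Z$ the representation $L_x'$ is de Rham with nonnegative Hodge--Tate weights, so $\Fil^0D_{\crys}(L_x')=D_{\crys}(L_x')$. For infinitely many $x\in Z$, this space has an eigenvector with eigenvalue $p^{n_x+h}\alpha_p(x)=p^ha_p(x)$. By Theorem \ref{thmkisin}, $p^h$ is an eigenvalue of $\varphi$ on $D_{\crys}(L_{i,x_0}\otimes\chi^{-h})$. Untwisting gives the result.
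\end{proof}

\begin{proposition}
\label{propL}
We have $D_\ell(L_{x_0})^{\varphi=1}\ne 0$ for every $\ell\in S$, and $L$ has rank at least $2$.
\end{proposition}

\begin{proof}
Let $\ell\in S$. By Proposition \ref{propRpi} (c), $\alpha_\ell(x)$ is an eigenvalue of $\varphi$ on $D_\ell(R_{\pi_x})$ for all $x\in Z$. For $i>1$ we have $D_\ell(L_{i,x_0})^{\varphi=1}=0$ by Lemma \ref{lemnoone}. So by Lemma \ref{lemspecialize}, $\alpha_\ell(x)$ is an eigenvalue on $D_\ell(L_{i,x})$ for only finitely many $x\in Z$. By \eqref{eqsum}, it is therefore an eigenvalue on $D_\ell(L_x)$ for almost all $x\in Z$. Lemma \ref{lemspecialize} with $i=1$ gives the first assertion.

Suppose that $L$ has rank $1$. Then for almost all $x\in Z$, the character $L_x$ is crystalline at $p$ with Frobenius eigenvalue $\alpha_p(x)$. Its Hodge--Tate weight is thus $-e$, where $e=-v_p(\alpha_p(x))\geq n_x$. The character $L_x\otimes\chi^{-e}$ of $G_S$ is unramified at $p$, so it has finite order by class field theory. Hence for $\ell\notin S$, the element $\Frob_\ell$ acts on $L_x$ by a number of complex absolute value $\ell^{-e}$. Proposition \ref{propRpi} (a) now gives $n_x\leq e\leq 3$. This is absurd, as the $n_x$ are unbounded.
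\end{proof}

\subsection{The Selmer class and the symmetric cube}

\begin{proof}[Proof (of Theorem \ref{thmB})]
Put $\overline{L}=L/\mf{m}L$. By Lemma \ref{lemribet}, there is a surjection from $\overline{L}$ onto the trivial representation $\kappa$. Its kernel $Y$ is nonzero by Proposition \ref{propL}, and it has no trivial Jordan--H\"older factor. Dividing $\overline{L}$ by a maximal proper submodule of $Y$ gives an extension
\[0\to W\to\mc{E}\to\kappa\to 0\]
with $W$ simple and nontrivial. It does not split, since $W$ is not a quotient of $\overline{L}$.

Extend scalars to $\Qpb$ through $x_0$. The extension remains nonsplit and $W$ remains semisimple. The semisimplification of $Y$ is a direct summand of $V\oplus\chi$, and hence so is $W$.

Let $\ell\in S$. By Lemma \ref{lemnoone} we have $D_\ell(Y)^{\varphi=1}=0$, so $D_\ell(\overline{L})^{\varphi=1}$ injects into $D_\ell(\Qpb)$. The source of this map is nonzero by Proposition \ref{propL}, and the map factors through $D_\ell(\mc{E})$. Thus $D_\ell(\mc{E})\to D_\ell(\Qpb)$ is nonzero. The same holds for $\ell\notin S$, where $\mc{E}$ is unramified. Therefore $\mc{E}$ defines a nonzero class in
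\[H_f^1(\Q,W)\subset H_f^1(\Q,V)\oplus H_f^1(\Q,\chi)=H_f^1(\Q,V).\qedhere\]
\end{proof}

\begin{proof}[Proof (of Theorem \ref{thmA})]
Let $\pi_F$ be the unitary automorphic representation attached to $F$. By Kim and Shahidi \cite[Theorem 6.1]{KS02}, the symmetric cube lift $\tau=\Sym^3\pi_F$ exists on $GL_4(\A)$, and it is cuspidal because $F$ is a non-CM form of weight at least $2$. It is self dual because $\pi_F$ is.

The parameter $\rec(\tau_\infty)$ is the sum of the inductions from $\C^\times$ of $(z/\vert z\vert)^{3(k-1)}$ and $(z/\vert z\vert)^{k-1}$. As $k$ is even, these are distinct irreducible symplectic representations. So $\rec(\tau_\infty)$ is not orthogonal, and $\tau$ is of symplectic type by \cite[Theorem 1.4.2]{Art13}. We have $w_1=\frac{3(k-1)}{2}$ and $w_2=\frac{k-1}{2}$, and $w_2>\frac12$ because $k\geq 4$.

The representation $V_F$ is semisimple, since $\rho_F$ is. It has the same Frobenius traces as $R(\tau,1/2)$ at almost all primes, so the two are isomorphic. Thus $L(s,V_F)$ is the finite part of $L(s+\frac12,\tau)$. The archimedean factor is finite and nonzero at $s=0$, so a central zero of odd order means that $\epsilon(1/2,\tau)=-1$. Theorem \ref{thmB} now gives $H_f^1(\Q,V_F)\ne 0$.
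\end{proof}

\end{document}
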